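\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb,enumerate}

\newcommand{\BR}{{\mathbb R}}
\newcommand{\BP}{{\mathbb P}}
\newcommand{\BE}{{\mathbb E}}
\newcommand{\EE}{{\mathcal E}}
\newcommand{\fch}{{\mathbf 1}}
\DeclareMathOperator{\Cp}{Cap}
\DeclareMathOperator{\dyw}{div}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Capacities and Wiener's criterion for local and nonlocal parabolic operators with measurable coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the capacity $\Cp$ associated with $\partial_t+L_t$, where $L_t$ is a uniformly elliptic divergence form operator, or a nonlocal operator of stable type, with coefficients only measurable in time and space. Let $\Gamma$ be the fundamental solution with pole at $o$. We prove that the space-time process started at $o$ hits a Borel set $B$ with probability between $1-e^{-cW(B)}$ and $W(B)$, where $W(B)=\int_0^\infty\Cp(B\cap\{\Gamma>\lambda\})\,d\lambda$. It follows that Wiener's criterion for boundary regularity, proved by Evans and Gariepy for the heat equation and by Fabes, Garofalo and Lanconelli for $C^1$-Dini coefficients, holds with no regularity of the coefficients. We also show that the Kolmogorov--Petrovsky test, written in terms of $\Gamma$, is the same for all uniformly elliptic divergence form operators. The main theorems also cover Dirichlet spaces with the Harnack inequality and kinetic operators with rough coefficients.
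\end{abstract}

\section{Introduction}

Let $O$ be a bounded open subset of $\BR^{1+d}$. Consider the Dirichlet problem
\begin{equation}
\label{eq1.1}
\partial_tu+L_tu=0\quad\mbox{in }O,\qquad u=f\quad\mbox{outside }O
\end{equation}
(the usual sign is obtained by reversing time). A point $o\in\partial O$ is regular if, for every bounded continuous $f$, the generalized solution of (\ref{eq1.1}) tends to $f(o)$ at $o$. We take $o=(0,0)$. We denote by $\Gamma$ the fundamental solution of the adjoint equation with pole at $o$, and by $\Cp$ the parabolic capacity. For $L_t=\Delta$, Evans and Gariepy \cite{EG} proved that $o$ is regular if and only if
\begin{equation}
\label{eq1.2}
\int_1^\infty\Cp(\{\Gamma>\lambda\}\setminus O)\,d\lambda=\infty.
\end{equation}
The necessity had been shown by Lanconelli \cite{L1}. The criterion was extended to divergence form operators with smooth coefficients by Garofalo and Lanconelli \cite{GL}, and with $C^1$-Dini coefficients by Fabes, Garofalo and Lanconelli \cite{FGL}. It is also known on the Heisenberg group \cite{GS} and, very recently, for generalized Kolmogorov equations \cite{G}. For related criteria at infinity, for removable singularities and for the $p$-parabolic equation, see \cite{Ab}, \cite{AT} and \cite{AP}.

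In the elliptic case, measurable coefficients are covered by the theorem of Littman, Stampacchia and Weinberger \cite{LSW}: the regular points are those of the Laplacian. No such reduction exists for (\ref{eq1.1}), because by Petrovsky's test \cite{Pe} even $\partial_t+\Delta$ and $\partial_t+2\Delta$ have different regular points. For measurable coefficients, or more generally under two-sided Gaussian bounds, there are necessary conditions and sufficient conditions in terms of capacity, but they do not match \cite{GZ,L2,LTU}. There is also an exact test of Landis type \cite{TU}. Its terms are the potentials of shells on which $\Gamma$ varies by an unbounded factor. As far as we know, it has remained open whether (\ref{eq1.2}) characterizes regularity for measurable coefficients.

The capacity itself makes sense in much greater generality. Pierre \cite{Pi} studied it for operators $L_t$ generated by Dirichlet forms with a common domain. In this setting Klimsiak and Rozkosz \cite{KR} proved that the analytic and probabilistic capacities have the same null sets, namely the sets avoided by the associated process. They also described the bounded measures which vanish on these sets. Here we ask what the capacity says about the sets which are hit. Our two model classes are
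\begin{equation}
\label{eq1.3}
L_tu=\dyw(a(t,x)\nabla u),
\end{equation}
where $a$ is measurable, bounded and uniformly elliptic (not necessarily symmetric), and
\begin{equation}
\label{eq1.4}
L_tu(x)=\mbox{p.v.}\int_{\BR^d}(u(y)-u(x))J(t,x,y)\,dy,
\end{equation}
where $J$ is measurable, symmetric in $x,y$ and comparable with $|x-y|^{-d-\alpha}$ for some $\alpha\in(0,2)$.

Let $Z$ be the space-time process generated by $\partial_t+L_t$. Our main result is that for every Borel set $B\subset\{t>0\}$,
\begin{equation}
\label{eq1.5}
1-e^{-cW(B)}\le\BP_o(Z\mbox{ hits }B)\le W(B),
\end{equation}
where $W(B)=\int_0^\infty\Cp(B\cap\{\Gamma>\lambda\})\,d\lambda$ and $c>0$ depends only on the structural constants. We also prove the following.
\begin{enumerate}[{-}]
\item Wiener's criterion (\ref{eq1.2}) and its counterpart at infinity hold for (\ref{eq1.3}) and (\ref{eq1.4}) (Theorem \ref{th5.2}). For (\ref{eq1.3}), one may use in (\ref{eq1.2}) the capacity of the heat equation.

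\item The Wiener integral controls the decay of solutions at the boundary along the level sets of $\Gamma$ (Theorem \ref{th5.3}). This is a parabolic analogue of Maz'ya's estimate \cite{Ma}.

\item For every operator (\ref{eq1.3}), the origin is regular for the domain $\{\Gamma(t,x)>t^{-d/2}e^{-h(t)}\}$ if and only if
\[
\int_0h(t)^{d/2}e^{-h(t)}\,\frac{dt}{t}=\infty,
\]
under a monotonicity assumption (Theorem \ref{th6.1}). This is the Kolmogorov--Petrovsky test, and the coefficients do not enter it. It yields a law of the iterated logarithm for $\Gamma(Z_t)$ with constant exactly $1$.

\item Criterion (\ref{eq1.2}) can fail if one assumes only that the Dirichlet forms are comparable with that of $(-\Delta)^{\alpha/2}$ (Example \ref{ex7.2}). So the assumptions of \cite{KR} alone do not suffice.
\end{enumerate}

We prove (\ref{eq1.5}) and Wiener's criterion for Markov processes satisfying four conditions stated in Section \ref{sec2}. These also hold on Dirichlet spaces with volume doubling and the Poincar\'e inequality, and for kinetic operators with rough coefficients.

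We count the shells $\{\Gamma\approx2^k\}$ in which $B$ is hit and estimate the second moment of their number. This scheme is classical \cite{La}. Uchiyama \cite{U} gave a probabilistic proof of the criterion for the heat operator, and Benjamini, Pemantle and Peres \cite{BPP} used a second moment to compare hitting probabilities with a different capacity, built on the Martin kernel. We also use the last exit description of equilibrium measures, due to Chung \cite{Ch}.

The difficulty is that the shells all accumulate at the pole, so the Harnack inequality does not separate them. In \cite{EG,FGL,GL} this is overcome by a strong Harnack inequality on the sets $\{\Gamma>\lambda\}$. Its proof needs pointwise information on derivatives of $\Gamma$, which is not available here. Our substitute is Theorem \ref{th4.4}. It rests on the observation that $\Gamma(Z_t)$ is unlikely to fall far below its initial value before the process forgets its starting point, even if that point lies deep in the tail of $\Gamma$.

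\section{Preliminaries}
\label{sec2}

\subsection{Space-time processes and capacity}

Fix a locally compact separable metric space $E$ and a Radon measure $m$ on it. Put $E^1=\BR\times E$, $E_+=(0,\infty)\times E$ and $m_t=\delta_t\otimes m$. The time coordinate of $z\in E^1$ is denoted by $t(z)$. For probability measures we write $\|\mu-\nu\|=\sup_A|\mu(A)-\nu(A)|$.

We are given a Hunt process on $E^1$ with infinite life time whose time coordinate is the uniform motion to the right. We parametrize paths by this coordinate. Thus under $\BP_z$ the process $Z_t$ is defined for $t\ge t(z)$, and $Z_t\in\{t\}\times E$. We write $\BP_\nu=\int\BP_z\,\nu(dz)$ and assume that $m$ is invariant:
\begin{equation}
\label{eq2.1}
\BP_{m_s}(Z_t\in\cdot\,)=m_t,\quad s<t.
\end{equation}
For a Borel set $B$, let $\sigma_B$ be the infimum of the times $t$, strictly later than the starting time, at which $Z_t\in B$. Let $H_B=\{\sigma_B<\infty\}$. If $B\subset(s,\infty)\times E$, we put
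\[
\Cp(B)=\BP_{m_s}(H_B).
\]
By (\ref{eq2.1}), this does not depend on $s$. Clearly $\Cp$ is increasing and countably subadditive, and $\Cp(\{t\}\times A)=m(A)$. Remark \ref{rem2.5} relates it to the usual definitions.

We recall two properties of Hunt processes (see \cite[Section I.10]{BG}). Let $\nu$ be a $\sigma$-finite measure on $\{s\}\times E$, and consider subsets of $(s,\infty)\times E$. For Borel $B$,
\begin{equation}
\label{eq2.2}
\BP_\nu(H_B)=\sup\{\BP_\nu(H_K):K\subset B,\ K\mbox{ compact}\}.
\end{equation}
For compact $K_n\downarrow K$ with $\BP_\nu(H_{K_1})<\infty$, quasi-left continuity gives
\begin{equation}
\label{eq2.3}
\BP_\nu(H_{K_n})\downarrow\BP_\nu(H_K).
\end{equation}

We fix a point $o$ with $t(o)=0$. We assume that there is a continuous function $\Gamma:E_+\to(0,\infty)$ such that
\begin{equation}
\label{eq2.4}
\BP_o(Z_t\in\cdot\,)=\Gamma\cdot m_t,\quad t>0.
\end{equation}
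For $\lambda>0$ and Borel $B\subset E_+$ we put
\begin{gather*}
\Omega_\lambda=\{z\in E_+:\Gamma(z)>\lambda\},\qquad
\tau_\lambda=\sigma_{E_+\setminus\Omega_\lambda},\qquad
T_\lambda=\sup_{z\in\Omega_\lambda}t(z),\\
W(B)=\int_0^\infty\Cp(B\cap\Omega_\lambda)\,d\lambda.
\end{gather*}

\begin{definition}
The point $o$ is regular for $B$ if $\BP_o(\sigma_B=0)=1$.
\end{definition}

\subsection{Assumptions}

Let $\delta(z,w)$ be a continuous function, defined for $t(z)\le t(w)$, such that $\delta(z,z)=0$ and $\delta(z,w)\ge t(w)-t(z)$. It plays the role of a parabolic distance, measured in units of time. We define the forward cylinder, its lid and the volume of the lid by
\begin{gather*}
Q(z,r)=\{w:t(w)\ge t(z),\ \delta(z,w)\le r\},\\
D(z,r)=\{w\in Q(z,r):t(w)=t(z)+r\},\qquad v(z,r)=m_{t(z)+r}(D(z,r)).
\end{gather*}
We assume that $0<v(z,r)<\infty$, that $v(o,r)\to0$ as $r\to0$, and that $v(o,r)\to\infty$ as $r\to\infty$. Moreover, there are $C_0\ge1$, $N>0$ and $\theta\in(0,1]$ such that the following hold whenever $0<r\le R$.
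\begin{enumerate}
\item[(A1)] $\delta(z,w')\le C_0(\delta(z,w)+\delta(w,w'))$ if $t(z)\le t(w)\le t(w')$. If $z\in Q(z',R)$, then
\[
m_t(Q(z',R))\le C_0(R/r)^Nv(z,r),\quad t\in\BR.
\]
\item[(A2)] For every $z$,
\[
\BP_z\big(Z_t\notin Q(z,R)\mbox{ for some }t\in[t(z),t(z)+r]\big)\le C_0(r/R)^\theta.
\]
\item[(A3)] If $w\in Q(z,r)$, then
\[
\|\BP_z(Z_{t(z)+R}\in\cdot\,)-\BP_w(Z_{t(z)+R}\in\cdot\,)\|\le C_0(r/R)^\theta.
\]
\item[(A4)] If $z\in E_+$ and $R\le\ell(z):=\delta(o,z)/C_0$, then
\[
\Gamma(z)\le C_0\inf_{Q(z,r)}\Gamma+C_0(r/R)^\theta\inf_{D(z,R)}\Gamma.
\]
\end{enumerate}
By the Markov property, the bound in (A3) extends to all events determined by the path from time $t(z)+R$ on. Taking $r=R$ in (A4) gives the Harnack inequality
\begin{equation}
\label{eq2.5}
\Gamma(z)\le2C_0\inf_{D(z,R)}\Gamma,\quad 0<R\le\ell(z).
\end{equation}
These assumptions are in force in Sections \ref{sec3}--\ref{sec5}. There $C$ and $c$ denote positive constants which depend only on $C_0,N,\theta$ and may change from line to line.

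\subsection{Operators satisfying the assumptions}

In each example below there is a continuous, strictly positive Feller transition density $p(s,x;t,y)$, with integral $1$ in $x$ and in $y$. It defines a Hunt process satisfying (\ref{eq2.1}) and (\ref{eq2.4}) with $\Gamma=p(o;\cdot)$. The generalized solution of (\ref{eq1.1}) is $u(z)=\BE_zf(Z_{\sigma_{O^c}})$. A point $o\in\partial O$ is regular in the sense of the Introduction if and only if it is regular for $E_+\setminus O$ (see \cite[Chapters VI, VII]{BH}).

\begin{example}
\label{ex2.1}
Let $L_t$ be given by (\ref{eq1.3}), let $m$ be Lebesgue measure, and let $\delta((s,x),(t,y))=\max\{t-s,|x-y|^2\}$. Then (A1) holds with $N=d/2$. Aronson's bounds \cite{Ar} say that
\begin{equation}
\label{eq2.6}
C^{-1}t^{-d/2}e^{-C|x-y|^2/t}\le p(s,x;s+t,y)\le Ct^{-d/2}e^{-|x-y|^2/(Ct)}.
\end{equation}
The upper bound implies that the paths are continuous. It also gives (A2). Indeed, suppose that at each fixed time of an interval, and from each starting point, the displacement exceeds $\rho$ with probability at most $\eta$. By the strong Markov property, the maximal displacement then exceeds $2\rho$ with probability at most $2\eta$.

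Condition (A3) is Nash's H\"older estimate for the bounded solution $w\mapsto\BP_w(Z_{t(z)+R}\in A)$.

To check (A4), extend $\Gamma$ by zero to $t\le0$. It is then a nonnegative weak solution of $\partial_t\Gamma=\dyw(a^T\nabla\Gamma)$ away from $o$. Let $z=(t,x)$ and $\delta(o,z)\ge5R$, so that $o\notin(t-2R,t+2R)\times B(x,2\sqrt R)$. Let $M$ be the supremum of $\Gamma$ over $(t-R/2,t+R/2)\times B(x,\sqrt R)$. The Harnack inequality and the H\"older estimate \cite{Ar,Mo,Na} give
\[
M\le C\inf_{D(z,R)}\Gamma,\qquad
\Gamma(z)-\inf_{Q(z,r)}\Gamma\le C(r/R)^\theta M\quad\mbox{for }r\le R/4.
\]
For $r>R/4$ we use $\Gamma(z)\le M$. This proves (A4).
\end{example}

\begin{example}
\label{ex2.2}
Let $L_t$ be given by (\ref{eq1.4}), and let $\delta((s,x),(t,y))=\max\{t-s,|x-y|^\alpha\}$. Then (A1) holds with $N=d/\alpha$. Bounded solutions satisfy a scale invariant H\"older estimate \cite{KW2,Ko}, which gives (A3). Moreover,
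\begin{equation}
\label{eq2.7}
p(z;w)\asymp(t(w)-t(z))\,\delta(z,w)^{-1-d/\alpha}.
\end{equation}
For time independent kernels this is due to Chen and Kumagai \cite{CK}. For time dependent kernels the upper bound is proved in \cite{KW1}. The lower bound follows near the diagonal from the Harnack inequality \cite{KW2}, and elsewhere by forcing one jump, as in \cite{CK}.

As before, (\ref{eq2.7}) gives (A2). If $w\in Q(z,r)$ and $r\le\delta(o,z)$, then $t(w)\ge t(z)$ and $\delta(o,w)\le C\delta(o,z)$. Hence $\Gamma(z)\le C\Gamma(w)$, and (A4) holds.
\end{example}

\begin{example}
Let $\EE^{(t)}$ be symmetric strongly local regular Dirichlet forms on $L^2(E;m)$ with a common domain, measurable in $t$ and uniformly comparable with $\EE^{(0)}$. Suppose that the intrinsic metric $\rho$ of $\EE^{(0)}$ is complete and unbounded, and induces the topology of $E$. Suppose also that volume doubling and the Poincar\'e inequality hold. By Sturm's theorems \cite{St2,St3}, we have two-sided Gaussian bounds, the parabolic Harnack inequality and the H\"older estimate. So the argument of Example \ref{ex2.1} applies with $\delta=\max\{t-s,\rho(x,y)^2\}$.
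\end{example}

\begin{example}
Let $E=\BR^d\times\BR^d$ and $L_t=y\cdot\nabla_x+\dyw_y(a(t,x,y)\nabla_y)$, with $a$ symmetric, measurable, bounded and uniformly elliptic. For $z=(t,x,y)$ and $w=(t+s,x',y')$ put
\[
\delta(z,w)=\max\{s,|y'-y|^2,|x'-x-sy|^{2/3}\}.
\]
Then (A1) holds with $N=2d$. By \cite{AIN},
\[
p(z;w)\le Cs^{-2d}\exp\big(-c|y'-y|^2/s-c|x'-x-sy|^2/s^3\big).
\]
The H\"older estimate and the Harnack inequality are proved in \cite{GIMV}. The version in \cite{AEP}, applied in a cylinder around $z$ of size a large multiple of $R$, bounds a nonnegative solution on a cylinder of size $cR$ around $z$ by $C$ times its infimum over $D(z,R)$. So the argument of Example \ref{ex2.1} applies again.
\end{example}

\begin{remark}
\label{rem2.5}
In these examples, for compact $K$ we have $\BP_z(H_K)=\int p(z;w)\,\mu_K(dw)$, where $\mu_K$ is the equilibrium measure (see \cite[Section VI.4]{BG}). Integrating against $m_s$ shows that $\Cp(K)=\mu_K(K)$. Thus $\Cp$ is the usual parabolic capacity.

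Suppose that the operators $L_t$ are generated by uniformly comparable Dirichlet forms with domain $V$, as in \cite{KR}, and fix $T>0$. By Pierre's theorem \cite[Theorem 1]{Pi}, the capacity of an open set $U\subset(0,T)\times E$ is comparable with
\[
\inf\{\|u\|^2_{L^2(0,T;V)}+\|\partial_tu\|^2_{L^2(0,T;V')}:u\ge\fch_U\mbox{ a.e.}\}.
\]
By (\ref{eq2.2}) and (\ref{eq2.3}), two families with the same $V$ therefore have comparable capacities on Borel subsets of $(0,T)\times E$. This fact is not used in Sections \ref{sec3}--\ref{sec5}.
\end{remark}

\section{Parabolic capacity and the fundamental solution}
\label{sec3}

In this section we prove the upper bound in (\ref{eq1.5}) and record some properties of the sets $\Omega_\lambda$.

\begin{lemma}
\label{lem3.1}
If $z\in Q(z',R)$ and $0<r\le R$, then
\[
\Cp(Q(z',R))\le C(R/r)^Nv(z,r).
\]
In particular, compact subsets of $E_+$ have finite capacity.
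\end{lemma}
\begin{proof}
Choose $A\ge1$ with $C_0A^{-\theta}=1/2$. Put $T=t(z')+R$ and $Q'=Q(z',C_0(1+A)R)$. If $w\in Q(z',R)$, then $Q(w,AR)\subset Q'$ by (A1), so $\BP_w(Z_T\in Q')\ge1/2$ by (A2). The set $Q(z',R)$ is closed, so the strong Markov property and (\ref{eq2.1}) give $\Cp(Q(z',R))\le2m_T(Q')$. It remains to apply (A1).
\end{proof}

For $U,U'\subset E_+$, let $H_{U,U'}$ be the event that $Z_t\in U$ and $Z_{t'}\in U'$ for some $t\le t'$.

\begin{lemma}
\label{lem3.2}
For nonempty open sets $U,U'\subset E_+$,
\begin{gather}
\label{eq3.1}
\Big(\inf_U\Gamma\Big)\Cp(U)\le\BP_o(H_U)\le W(U),\\
\label{eq3.2}
\BP_o(H_{U,U'})\le\Big(\sup_U\Gamma\Big)\Cp(U').
\end{gather}
\end{lemma}
\begin{proof}
Let $\Pi_n=\{j2^{-n}:1\le j\le n2^n\}$. Let $G_n$ be the event that $Z_t\in U$ and $Z_{t'}\in U'$ for some $t\le t'$ in $\Pi_n$. On $G_n$, let $L$ be the largest such $t$. The event $\{L=t\}$ is determined by the path from time $t$ on. By the Markov property, (\ref{eq2.1}) and (\ref{eq2.4}),
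\[
\BP_o(L=t)=\BE_{m_0}(\Gamma(Z_t);L=t).
\]
Summing over $t\in\Pi_n$ we get
\begin{equation}
\label{eq3.3}
\BP_o(G_n)=\BE_{m_0}(\Gamma(Z_L);G_n).
\end{equation}
The paths are right-continuous and the sets are open, so $G_n\uparrow H_{U,U'}$. Since $Z_L\in U$ and $G_n\subset H_{U'}$, this proves (\ref{eq3.2}). With $U'=U$ it gives the first inequality in (\ref{eq3.1}). The second follows from (\ref{eq3.3}) on integrating the bound
\[
\BP_{m_0}(G_n\cap\{\Gamma(Z_L)>\lambda\})\le\Cp(U\cap\Omega_\lambda)
\]
over $\lambda>0$.
\end{proof}

\begin{proposition}
\label{prop3.3}
For every Borel set $B\subset E_+$,
\begin{equation}
\label{eq3.4}
\BP_o(H_B)\le W(B)\le\Big(\sup_B\Gamma\Big)\Cp(B).
\end{equation}
Moreover, $W(B)$ is the supremum of $W(K)$ over compact $K\subset B$.
\end{proposition}
\begin{proof}
The second inequality is clear. Let $K\subset E_+$ be compact. Choose open sets $U_n\supset K$ whose closures $K_n\subset E_+$ are compact and decrease to $K$. By (\ref{eq3.1}),
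\[
\BP_o(H_K)\le\int_0^\infty\Cp(K_n\cap\{\Gamma\ge\lambda\})\,d\lambda.
\]
By (\ref{eq2.3}) and dominated convergence, the right-hand side tends to the same integral with $K$ in place of $K_n$, and this equals $W(K)$. Now (\ref{eq2.2}) gives (\ref{eq3.4}) for Borel sets.

By (\ref{eq2.2}), there is an increasing sequence of compact sets $K'_n\subset B$ such that $\Cp(K'_n\cap\Omega_\lambda)\uparrow\Cp(B\cap\Omega_\lambda)$ for all rational $\lambda$. By monotonicity in $\lambda$, the same holds for almost all $\lambda$. Hence $W(K'_n)\uparrow W(B)$.
\end{proof}

\begin{lemma}
\label{lem3.4}
Let $\lambda>0$.
\begin{enumerate}[\rm(i)]
\item $\Cp(\Omega_\lambda)\le1/\lambda$.
\item $\tau_\lambda>0$ $\BP_o$-a.s.
\item $\Gamma(z)v(z,\ell(z))\le2C_0$ for $z\in E_+$.
\item $T_\lambda<\infty$, and $T_\lambda\to0$ as $\lambda\to\infty$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (i) follows from (\ref{eq3.1}). By (A2), $\BP_o$-almost every path stays in $Q(o,R)$ for some time. Apply (\ref{eq3.4}) to $(Q(o,R)\cap E_+)\setminus\Omega_\lambda$ and use Lemma \ref{lem3.1}. This gives $\BP_o(\tau_\lambda=0)\le C\lambda v(o,R)$, and (ii) follows on letting $R\to0$.

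Part (iii) follows from (\ref{eq2.5}), because $\int\Gamma\,dm_t=1$. Finally, let $z\in\Omega_\lambda$ and $t(z)\ge r$. Then $D(o,r)\subset Q(o,\delta(o,z))$, so by (A1) and (iii), $v(o,r)\le Cv(z,\ell(z))\le C/\lambda$. Since $v(o,r)$ is positive and tends to infinity with $r$, we get (iv).
\end{proof}

\section{Oscillation of solutions on the level sets}
\label{sec4}

Here we show that the process forgets its starting point before $\Gamma(Z_t)$ drops by a large factor. We put
\[
\beta=\frac1{4(N+\theta)},\qquad\gamma=\beta\theta.
\]
The first lemma finds a scale below which $\Gamma$ does not drop, and above which it grows at least like a power.

\begin{lemma}
\label{lem4.1}
For every $z\in E_+$ there is $\varrho\in(0,\ell(z)]$ such that
\[
\inf_{Q(z,\varrho/2)}\Gamma\ge\frac{\Gamma(z)}{2C_0},\qquad
\inf_{D(z,R)}\Gamma\ge\frac{\Gamma(z)}{2C_0}\Big(\frac R\varrho\Big)^\theta\quad\mbox{for }0<R\le\ell(z).
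\]
\end{lemma}
\begin{proof}
Let $\varrho$ be the supremum of those $r\in(0,\ell(z)]$ for which $\inf_{Q(z,r)}\Gamma\ge\Gamma(z)/(2C_0)$. By (A4) with $R=\ell(z)$, all small $r$ have this property. So $\varrho>0$, and the first inequality holds.

For $R\le\varrho$, the second inequality follows from (\ref{eq2.5}). If $\varrho<r\le R\le\ell(z)$, then (A4) gives
\[
\Gamma(z)\le\tfrac12\Gamma(z)+C_0(r/R)^\theta\inf_{D(z,R)}\Gamma,
\]
and we let $r\downarrow\varrho$.
\end{proof}

\begin{lemma}
\label{lem4.2}
Let $z\in E_+$, $\varepsilon\in(0,1)$ and $F=E_+\setminus\Omega_{\varepsilon\Gamma(z)}$. Let $q(s,s')$ be the $\BP_z$-probability that $Z_t\in F$ for some $t\in[t(z)+s,t(z)+s']$. If $0<r\le s\le s'\le R$, then
\begin{equation}
\label{eq4.1}
q(s,s')\le C_0\Big(\frac{s'}R\Big)^\theta+C_0\Big(\frac rs\Big)^\theta
+C\varepsilon\Big(\frac Rr\Big)^N\frac{\Gamma(z)}{\inf_{D(z,r)}\Gamma}.
\end{equation}
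\end{lemma}
\begin{proof}
Let $G$ be the event that $Z_t\in F\cap Q(z,R)$ for some $t\ge t(z)+s$, and let $D=D(z,r)$. By (A2) and (A3),
\[
q(s,s')\le C_0(s'/R)^\theta+C_0(r/s)^\theta+\inf_{w\in D}\BP_w(G).
\]
The Markov property at time $t(z)+r$ and (\ref{eq2.4}) give
\[
v(z,r)\Big(\inf_D\Gamma\Big)\inf_{w\in D}\BP_w(G)\le\BP_o(G).
\]
On the other hand, by (\ref{eq3.4}) and Lemma \ref{lem3.1},
\[
\BP_o(G)\le\varepsilon\Gamma(z)\Cp(Q(z,R))\le C\varepsilon\Gamma(z)(R/r)^Nv(z,r).
\]
These three inequalities imply (\ref{eq4.1}).
\end{proof}

\begin{proposition}
\label{prop4.3}
Let $z\in E_+$, $\varepsilon\in(0,1)$, $\lambda=\varepsilon\Gamma(z)$ and $T=\varepsilon^{-\beta}\delta(o,z)$. Then
\[
\BP_z(\tau_\lambda\le T)+\BP_o(\tau_\lambda\le T)\le C\varepsilon^\gamma.
\]
\end{proposition}
\begin{proof}
We use the notation of the last two lemmas and write $\ell=\ell(z)$. We may assume that $\varepsilon<1/(2C_0)$ and $\varepsilon^{1/(2\theta)}\le1/2$. Note that $\gamma\le1/4\le1-3\beta N$.

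{\em Step 1.} Put $s_0=\varepsilon^{1/(2\theta)}\varrho$. By Lemma \ref{lem4.1}, $Q(z,\varrho/2)$ does not meet $F$. Hence, by (A2),
\[
\BP_z(\tau_\lambda\le t(z)+s_0)\le C\varepsilon^{1/2}\le C\varepsilon^\gamma.
\]

{\em Step 2.} For $j\ge0$ such that $s_j:=2^js_0\le\ell$, put
\[
\varepsilon_j=\varepsilon(\varrho/s_j)^\theta=\varepsilon^{1/2}2^{-j\theta},\qquad
\eta_j=\varepsilon_j^{2\beta}.
\]
Then $\eta_j\le1$ and $\varepsilon_j=\eta_j^{2N+2\theta}$. Apply (\ref{eq4.1}) with $r=\eta_js_j$ and $R=2s_j/\eta_j$, and use Lemma \ref{lem4.1} to bound the infimum. We get
\[
q(s_j,2s_j)\le2C_0\eta_j^\theta+C\varepsilon_j\eta_j^{-2N-\theta}
\le C\eta_j^\theta=C\varepsilon^\gamma2^{-2\gamma\theta j}.
\]
The intervals $[s_j,2s_j]$ cover $[s_0,\ell]$. Therefore $q(s_0,\ell)\le C\varepsilon^\gamma$, however many of them there are.

{\em Step 3.} Apply (\ref{eq4.1}) with $s=\ell$, $s'=T$, $r=\varepsilon^\beta\ell$ and $R=\varepsilon^{-\beta}T$. Since $R/r=C_0\varepsilon^{-3\beta}$, it follows from (\ref{eq2.5}) that
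\[
q(\ell,T)\le2C_0\varepsilon^\gamma+C\varepsilon^{1-3\beta N}\le C\varepsilon^\gamma.
\]
Together with Steps 1 and 2, this proves the estimate for $\BP_z$.

{\em Step 4.} Let again $R=\varepsilon^{-\beta}T=C_0\varepsilon^{-2\beta}\ell$, so that $z\in Q(o,R)$. By (A2), (\ref{eq3.4}), Lemma \ref{lem3.1} and Lemma \ref{lem3.4}(iii),
\begin{align*}
\BP_o(\tau_\lambda\le T)&\le C_0\varepsilon^\gamma+\varepsilon\Gamma(z)\Cp(Q(o,R))\\
&\le C_0\varepsilon^\gamma+C\varepsilon^{1-2\beta N}\Gamma(z)v(z,\ell)\le C\varepsilon^\gamma.\qedhere
\end{align*}
\end{proof}

\begin{theorem}
\label{th4.4}
Let $\lambda>0$, $\varepsilon\in(0,1)$ and $z\in\Omega_\lambda\cup\{o\}$. Then
\begin{enumerate}[\rm(i)]
\item $\|\BP_z(Z_{\tau_{\varepsilon\lambda}}\in\cdot\,)-\BP_o(Z_{\tau_{\varepsilon\lambda}}\in\cdot\,)\|\le C\varepsilon^\gamma$;
\item $|\BP_z(H_B)-\BP_o(H_B)|\le C\varepsilon^\gamma$ for every Borel set $B\subset E_+\setminus\Omega_{\varepsilon\lambda}$;
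\item $\BP_z(\tau_{\varepsilon\lambda}\le T_\lambda)\le C\varepsilon^\gamma$.
\end{enumerate}
\end{theorem}
\begin{proof}
In (i) and (ii) we may assume that $z\in\Omega_\lambda$. Put $T=\varepsilon^{-\beta}\delta(o,z)$. Since $\tau_{\varepsilon\lambda}\ge\tau_{\varepsilon\Gamma(z)}$, Proposition \ref{prop4.3} gives
\begin{equation}
\label{eq4.2}
\BP_z(\tau_{\varepsilon\lambda}\le T)+\BP_o(\tau_{\varepsilon\lambda}\le T)\le C\varepsilon^\gamma.
\end{equation}
On the event $\{\tau_{\varepsilon\lambda}>T\}$, the time $\tau_{\varepsilon\lambda}$ is the first exit time from $\Omega_{\varepsilon\lambda}$ after $T$, and $B$ can be visited only after $T$. By (A3), the laws of $(Z_t)_{t\ge T}$ under $\BP_z$ and $\BP_o$ differ by at most $C_0\varepsilon^\gamma$. This proves (i) and (ii).

There is $w\in\Omega_\lambda$ with $\varepsilon^{-\beta}t(w)\ge T_\lambda$. Applying (\ref{eq4.2}) to $w$ we get (iii) for $\BP_o$. The event in (iii) is determined by the time coordinate of $Z_{\tau_{\varepsilon\lambda}}$, so the general case follows from (i).
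\end{proof}

\begin{remark}
In analytic terms, (i) is an oscillation estimate. A solution of the Dirichlet problem in $\Omega_{\varepsilon\lambda}$ with data $f$ oscillates by at most $C\varepsilon^\gamma\|f\|_\infty$ on $\Omega_\lambda$. This holds although the boundaries of the two sets meet at $o$.
\end{remark}

\section{Hitting probabilities and Wiener's criterion}
\label{sec5}

\begin{proposition}
\label{prop5.1}
For every Borel set $B\subset E_+$,
\begin{equation}
\label{eq5.1}
1-\BP_o(H_B)\le\frac C{C+W(B)}.
\end{equation}
\end{proposition}
\begin{proof}
First let $U$ be an open set with compact closure in $E_+$. For $k\in\mathbb Z$ put
\[
U_k=U\cap\{2^{k-1}<\Gamma<2^{k+1}\},\qquad p_k=\BP_o(H_{U_k}).
\]
These sets cover $U$, and only finitely many of them are nonempty. Let $S=\sum_k\fch_{H_{U_k}}$. By (\ref{eq3.1}), $\Cp(U_k)\le2^{1-k}p_k$. Hence
\begin{equation}
\label{eq5.2}
W(U)\le\sum_kW(U_k)\le\sum_k2^{k+1}\Cp(U_k)\le4\,\BE_oS.
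\end{equation}
We claim that
\begin{equation}
\label{eq5.3}
\BP_o(H_{U_k}\cap H_{U_l})\le p_kp_l+C2^{-\gamma(k-l)}p_k,\quad l\le k.
\end{equation}
This is trivial if $k-l\le3$, so let $k-l\ge4$. We consider the two possible orders of the visits. By (\ref{eq3.2}),
\[
\BP_o(H_{U_l,U_k})\le2^{l+1}\Cp(U_k)\le4\cdot2^{l-k}p_k.
\]
At time $\sigma_{U_k}$ the process is in $\overline{U_k}\subset\Omega_{2^{k-2}}$, whereas $U_l\subset E_+\setminus\Omega_{2^{l+1}}$. By the strong Markov property and Theorem \ref{th4.4}(ii),
\[
\BP_o(H_{U_k,U_l})\le p_k\sup_{z\in\overline{U_k}}\BP_z(H_{U_l})
\le p_k\big(p_l+C2^{-\gamma(k-l)}\big).
\]
This proves (\ref{eq5.3}). Summing it we get $\BE_oS^2\le(\BE_oS)^2+C\,\BE_oS$. By the Cauchy--Schwarz inequality,
\[
\BP_o(H_U)=\BP_o(S>0)\ge\frac{\BE_oS}{C+\BE_oS}.
\]
In view of (\ref{eq5.2}), this gives (\ref{eq5.1}) for $U$.

For a compact set, (\ref{eq5.1}) follows by approximation from outside, using (\ref{eq2.3}). For a Borel set it then follows from the last assertion of Proposition \ref{prop3.3}.
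\end{proof}

\begin{theorem}
\label{th5.2}
Let $B\subset E_+$ be a Borel set.
\begin{enumerate}[\rm(i)]
\item The point $o$ is regular for $B$ if and only if
\begin{equation}
\label{eq5.4}
\int_1^\infty\Cp(B\cap\Omega_\lambda)\,d\lambda=\infty.
\end{equation}
Otherwise $\sigma_B>0$ $\BP_o$-a.s.
\item The $\BP_o$-probability that $B$ is visited at arbitrarily large times is $1$ if $\int_0^1\Cp(B\cap\Omega_\lambda)\,d\lambda=\infty$, and is $0$ otherwise.
\end{enumerate}
In particular, Wiener's criterion {\rm(\ref{eq1.2})} holds for the operators {\rm(\ref{eq1.3})} and {\rm(\ref{eq1.4})}.
\end{theorem}
\begin{proof}
Put $g(\lambda)=\Cp(B\cap\Omega_\lambda)$. This function is nonincreasing, and $g(\lambda)\le1/\lambda$ by Lemma \ref{lem3.4}(i).

(i) For $b>0$ we have $W(B\cap\Omega_b)=bg(b)+\int_b^\infty g\,d\lambda$. If (\ref{eq5.4}) holds, this is infinite. So $B\cap\Omega_b$ is hit almost surely by (\ref{eq5.1}), and hence $\sigma_B\le T_b$. Letting $b\to\infty$ gives $\sigma_B=0$ a.s.

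If (\ref{eq5.4}) fails, then $W(B\cap\Omega_b)\to0$ as $b\to\infty$. Since $\tau_b>0$ a.s., we have
\[
\BP_o(\sigma_B=0)\le\BP_o(H_{B\cap\Omega_b})\le W(B\cap\Omega_b)\to0.
\]

(ii) By subadditivity of $\Cp$ and Lemma \ref{lem3.4}(i),
\[
\int_0^bg\,d\lambda-1\le W(B\setminus\Omega_b)\le\int_0^bg\,d\lambda.
\]
If the integral diverges, then $B\setminus\Omega_b$ is visited almost surely, necessarily not before $\tau_b$. Proposition \ref{prop4.3}, with $z$ fixed and $\varepsilon\to0$, shows that $\tau_b\uparrow\infty$ a.s. as $b\downarrow0$.

If the integral converges, then $\BP_o(H_{B\setminus\Omega_b})\to0$ as $b\to0$. This suffices, because every visit to $B$ after time $T_b$ is a visit to $B\setminus\Omega_b$.
\end{proof}

Let $q>1$ and $B_k=B\cap\{q^k\le\Gamma\le q^{k+1}\}$. For $q^k\le\lambda<q^{k+1}$ we have
\[
\Cp(B_{k+1})\le\Cp(B\cap\Omega_\lambda)\le\sum_{j\ge k}\Cp(B_j).
\]
Hence (\ref{eq5.4}) is equivalent to $\sum_{k\ge1}q^k\Cp(B_k)=\infty$, the series form of the criterion used in \cite{EG}.

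We now prove the quantitative version.

\begin{theorem}
\label{th5.3}
Let $B\subset E_+$ be a Borel set. For $0<\lambda<\lambda'$ and $z\in\Omega_{\lambda'}\cup\{o\}$,
\begin{equation}
\label{eq5.5}
\BP_z(\sigma_B\ge\tau_\lambda)\le2\exp\Big(-c\int_\lambda^{\lambda'}\Cp(B\cap\Omega_s)\,ds\Big).
\end{equation}
Moreover,
\begin{equation}
\label{eq5.6}
1-e^{-cW(B)}\le\BP_o(H_B)\le W(B).
\end{equation}
\end{theorem}
\begin{proof}
Put $I(b,b')=\int_b^{b'}\Cp(B\cap\Omega_s)\,ds$. By Lemma \ref{lem3.4}(i), $I(b,b')\le\log(b'/b)$. Let $A\ge1$ be a constant to be fixed later; the constants $C$ below do not depend on it. Let $n$ be the integer part of $I(\lambda,\lambda')/(4A)$. Choose
\[
\lambda=\lambda_0<\lambda_1<\dots<\lambda_n\le\lambda'\quad\mbox{with}\quad I(\lambda_i,\lambda_{i+1})=4A.
\]
Then $\lambda_{i+1}\ge e^{4A}\lambda_i$. Fix $0\le i<n$ and $z\in\Omega_{\lambda_{i+1}}\cup\{o\}$, and write $\tau=\tau_{\lambda_i}$.

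{\em Step 1.} Put $b=e^A\lambda_i$, $b'=e^{-A}\lambda_{i+1}$ and $B'=(B\cap\Omega_b)\setminus\Omega_{b'}$. Then
\[
W(B')\ge I(b,b')-b'\Cp(\Omega_{b'})\ge2A-1\ge A.
\]
By (\ref{eq5.1}) and Theorem \ref{th4.4}(ii), $1-\BP_z(H_{B'})\le C/A+Ce^{-\gamma A}$. By Theorem \ref{th4.4}(iii), $\BP_z(\tau\le T_b)\le Ce^{-\gamma A}$. Since $B'$ cannot be visited after time $T_b$, we conclude that
\begin{equation}
\label{eq5.7}
\BP_z(\sigma_B\ge\tau)\le C/A.
\end{equation}

{\em Step 2.} Let $1\le j\le i$. If $\Gamma(Z_\tau)\le\lambda_{i-j}$, then $\tau_{\lambda_{i-j}}=\tau\le T_{\lambda_i}$. So by Theorem \ref{th4.4}(iii),
\begin{equation}
\label{eq5.8}
\BP_z(\Gamma(Z_\tau)\le\lambda_{i-j})\le Ce^{-4\gamma Aj}.
\end{equation}

{\em Step 3.} Let $M_k$ be the supremum of $\BP_w(\sigma_B\ge\tau_\lambda)$ over $w\in\Omega_{\lambda_k}\cup\{o\}$. Put also $\lambda_{-1}=0$ and $M_{-1}=1$. We apply the strong Markov property at $\tau$, distinguishing the cases $\lambda_{i-j-1}<\Gamma(Z_\tau)\le\lambda_{i-j}$ for $0\le j\le i$. By (\ref{eq5.7}) and (\ref{eq5.8}),
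\[
M_{i+1}\le\frac CAM_{i-1}+C\sum_{j=1}^ie^{-4\gamma Aj}M_{i-j-1}.
\]
Fix $A$ so large that $C/A+C\sum_{j\ge1}(2e^{-4\gamma A})^j\le1/4$. By induction, $M_k\le2^{-k}$ for $-1\le k\le n$. This proves (\ref{eq5.5}).

Taking $z=o$ and letting $\lambda\to0$ and $\lambda'\to\infty$, we get $1-\BP_o(H_B)\le2e^{-cW(B)}$. We use this bound for large $W(B)$ and (\ref{eq5.1}) for the remaining values. After decreasing $c$, this gives the first inequality in (\ref{eq5.6}). The second is (\ref{eq3.4}).
\end{proof}

\begin{remark}
Let $u$ solve (\ref{eq1.1}), let $B=E_+\setminus O$, and suppose that $f=0$ on $B\cap\Omega_\lambda$. Then $|u(z)|\le\|f\|_\infty\BP_z(\sigma_B\ge\tau_\lambda)$ for $z\in O\cap\Omega_{\lambda'}$. So (\ref{eq5.5}) gives a rate of decay of $u$ at $o$.
\end{remark}

\section{Divergence form operators}
\label{sec6}

In this section $L_t$ is given by (\ref{eq1.3}) and $o=(0,0)$. The bounds (\ref{eq2.6}) leave an exponentially large uncertainty in the tail of $\Gamma$. Nevertheless, they suffice to evaluate the Wiener integral for domains of Petrovsky type.

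\begin{theorem}
\label{th6.1}
Let $\varphi(t)=t^{-d/2}e^{-h(t)}$ be a decreasing homeomorphism of $(0,\infty)$ onto itself, and let $B=\{(t,x)\in E_+:\Gamma(t,x)\le\varphi(t)\}$.
\begin{enumerate}[\rm(i)]
\item Suppose that $h(t)\to\infty$ as $t\to0$. Then $o$ is regular for $B$ if and only if the integral $\int h(t)^{d/2}e^{-h(t)}t^{-1}\,dt$ diverges at $0$.
\item Suppose that $h(t)\to\infty$ as $t\to\infty$. Then $B$ is visited at arbitrarily large times with $\BP_o$-probability $1$ if the same integral diverges at $\infty$, and with probability $0$ otherwise.
\end{enumerate}
\end{theorem}
\begin{proof}
Let $T>0$, $\lambda=\varphi(T)$ and $U=\Omega_\lambda\cap\{t<T\}$. We first show that
\begin{equation}
\label{eq6.1}
\Cp(B\cap\Omega_\lambda)=\Cp(U).
\end{equation}
Since $\varphi$ decreases, $B\cap\Omega_\lambda\subset U$. Conversely, $\BP_{m_0}$-almost every path is continuous and does not start at $o$. By (\ref{eq2.6}), $\Gamma(Z_t)\to0$ along such a path as $t\to0$. If the path visits $U$, then $0<\sigma_U<T$ and $\Gamma(Z_{\sigma_U})=\lambda<\varphi(\sigma_U)$. So its visits to $U$ shortly after $\sigma_U$ are visits to $B\cap\Omega_\lambda$. This proves (\ref{eq6.1}).

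Now let $h(T)$ be large. By (\ref{eq2.6}), $\Gamma(T,x)>\lambda$ if $|x|^2\le cTh(T)$. A continuous path through such a point is in $U$ just before time $T$. Hence $\Cp(U)\ge c(Th(T))^{d/2}$.

On the other hand, if $(t,x)\in U$, then by (\ref{eq2.6}),
\[
|x|^2\le Ct\big(h(T)+1+\log(T/t)\big)\le CTh(T).
\]
So $U$ is covered by at most $Ch(T)^{d/2}$ cylinders $Q((0,y),T)$. By Lemma \ref{lem3.1}, each has capacity at most $CT^{d/2}$. Therefore
\[
\Cp(B\cap\Omega_{\varphi(T)})\asymp(Th(T))^{d/2}.
\]

The function $h$ is continuous and locally of bounded variation, and $-d\varphi=\varphi\,(\frac d{2t}\,dt+dh)$. Hence, if $h$ is large on $[t_1,t_2]$,
\[
\int_{\varphi(t_2)}^{\varphi(t_1)}\Cp(B\cap\Omega_\lambda)\,d\lambda
\asymp\frac d2\int_{t_1}^{t_2}h^{d/2}e^{-h}\,\frac{dt}t+\int_{t_1}^{t_2}h^{d/2}e^{-h}\,dh.
\]
The absolute value of the last integral is at most $\int_0^\infty y^{d/2}e^{-y}\,dy$. Both assertions now follow from Theorem \ref{th5.2}.
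\end{proof}

For $L_t=\Delta$ we have $B=\{|x|^2\ge4t(h(t)-\frac d2\log4\pi)\}$, and we recover the classical test. In general, take $h(t)=q\log|\log t|$ near $0$ and near $\infty$, with $q>0$. The integral diverges exactly when $q\le1$, which gives the following law.

\begin{corollary}
For every operator {\rm(\ref{eq1.3})}, $\BP_o$-a.s.,
\[
\limsup_{t\to0}\frac{-\log(t^{d/2}\Gamma(Z_t))}{\log|\log t|}
=\limsup_{t\to\infty}\frac{-\log(t^{d/2}\Gamma(Z_t))}{\log\log t}=1.
\]
\end{corollary}

The comparison of regular points of (\ref{eq1.3}) with those of heat operators goes back to Lanconelli \cite{L2}. The next result gives it with the best thresholds.

\begin{proposition}
Assume that $a$ is symmetric and $\kappa_1I\le a\le\kappa_2I$. Let $0<\kappa<\kappa_1$ and $\kappa'>\kappa_2$. If $o$ is regular for $B$ with respect to $\partial_t+\kappa\Delta$, then it is regular with respect to $\partial_t+L_t$. If it is regular with respect to $\partial_t+L_t$, then it is regular with respect to $\partial_t+\kappa'\Delta$.
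\end{proposition}
\begin{proof}
By Theorem \ref{th5.2} and Remark \ref{rem2.5}, it suffices to show that
\[
ct^{-d/2}e^{-|x|^2/(4\kappa t)}\le\Gamma(t,x)\le Ct^{-d/2}e^{-|x|^2/(4\kappa't)},
\]
with constants depending also on $\kappa,\kappa'$. The upper bound is known (see \cite{St2}).

For the lower bound we use Nash's logarithmic estimate \cite{Na} with a moving weight. By scaling we may take $t=1$. Fix $\phi\in C_c^\infty(B(0,1))$ with $\int\phi^2=1$, and a small $\eta>0$. Put $\xi=x/(1-2\eta)$, $\phi_s(y)=\phi(y-(s-\eta)\xi)$, $w=\log\Gamma$ and $g(s)=\int w(s,y)\phi_s^2(y)\,dy$. Testing the equation with $\phi_s^2/\Gamma$, we get for almost every $s\in(\eta,1-\eta)$
\begin{align*}
g'(s)&=\int\big(\phi_s^2\,a\nabla w\cdot\nabla w-2\phi_s\,a\nabla w\cdot\nabla\phi_s+\phi_s^2\,\xi\cdot\nabla w\big)\,dy\\
&\ge-\frac{|\xi|^2}{4(1-\eta)\kappa_1}-\frac{\kappa_2}\eta\int|\nabla\phi|^2\,dy.
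\end{align*}
By (\ref{eq2.6}), $g(\eta)\ge-C_\eta$. By the Harnack inequality, $w(1,x)\ge g(1-\eta)-C_\eta$. It remains to choose $\eta$ so that $(1-\eta)(1-2\eta)\kappa_1\ge\kappa$.
\end{proof}

Petrovsky's test for $a=\kappa_1I$ and $a=\kappa_2I$ shows that one cannot allow $\kappa>\kappa_1$ or $\kappa'<\kappa_2$.

\section{Nonlocal operators}

Let $\Cp_\alpha$ be the capacity associated with $\partial_t-(-\Delta)^{\alpha/2}$. Combining Theorem \ref{th5.2} with (\ref{eq2.7}) and Remark \ref{rem2.5}, we get a criterion in which the kernel does not appear.

\begin{corollary}
Let $L_t$ be given by {\rm(\ref{eq1.4})}. The origin is regular for a Borel set $B\subset E_+$ if and only if
\[
\int_1^\infty\Cp_\alpha\big(\{(t,x)\in B:t>\lambda(t^{1/\alpha}+|x|)^{d+\alpha}\}\big)\,d\lambda=\infty.
\]
\end{corollary}

We close by showing that (A4) cannot be omitted from Theorem \ref{th5.2}, even for forms comparable with that of the fractional Laplacian.

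\begin{example}
\label{ex7.2}
For $n\ge n_0$, with $n_0$ large, put $\varepsilon_n=1/(n\log^2n)$. Given points $x_n\in\BR^d\setminus\{0\}$, put
\[
r_n=|x_n|^\alpha,\qquad t_n=\varepsilon_nr_n,\qquad s_n=\varepsilon_n^{\alpha/(d+\alpha)}r_n.
\]
Then $4t_n\le s_n$ and $s_n^{1/\alpha}\le|x_n|/2$. Let $x_n\to0$ so fast that the intervals $[t_n,2t_n]$ are disjoint, and the intervals $[\varepsilon_ns_n^{-d/\alpha},\varepsilon_n(2t_n)^{-d/\alpha}]$ are disjoint and tend to infinity. Define
\[
L_tu(x)=-(-\Delta)^{\alpha/2}u(x)
+\sum_n\fch_{[t_n,2t_n]}(t)\,\frac{u(x+x_n)+u(x-x_n)-2u(x)}{r_n}.
\]
The symbol of $-L_t$ lies between $|\xi|^\alpha$ and $5|\xi|^\alpha$. So the forms are symmetric and uniformly comparable, with domain $H^{\alpha/2}(\BR^d)$.

Under $\BP_o$ we have $Z_t=(t,S_t+Y_t)$. Here $S$ is the $\alpha$-stable process, and $Y$ is an independent process performing the jumps $\pm x_n$. The expected total number of these jumps is $2\sum_n\varepsilon_n<\infty$. In particular, (\ref{eq2.1}) and (\ref{eq2.4}) hold.

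Take $\delta$ as in Example \ref{ex2.2}, so that (A1) holds. The L\'evy measures $\nu_t$ are symmetric and satisfy $\int\min\{1,|y|^2/\rho^2\}\,\nu_t(dy)\le C\rho^{-\alpha}$. Hence a displacement larger than $\rho$ within time $r$ has probability at most $Cr\rho^{-\alpha}$, which is (A2). The increments contain an independent stable summand. So for $R\ge2r$ and $\rho^\alpha\ge r$, the left-hand side of (A3) is at most $Cr\rho^{-\alpha}+C\rho R^{-1/\alpha}$. The choice $\rho^\alpha=\sqrt{rR}$ gives (A3).

Let $B=\bigcup_nB_n$, where $B_n=[2t_n,s_n]\times\{|x-x_n|\le s_n^{1/\alpha}\}$. Apply (\ref{eq3.4}), (\ref{eq2.7}) and Lemma \ref{lem3.1} to the stable process. They show that $(t,S_t)$ hits $B_n$ with probability at most $C(s_n/r_n)^{1+d/\alpha}=C\varepsilon_n$. So almost surely it hits only finitely many of the sets $B_n$. Since $Y_t=0$ for all small $t$, the origin is not regular for $B$.

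On the other hand, $\BP_o(Y_t=x_n)\ge c\varepsilon_n$ for $t\ge2t_n$. So there is $c_1>0$ such that $\Gamma(t,x)>c_1\varepsilon_nt^{-d/\alpha}$ whenever $t\ge2t_n$ and $|x-x_n|\le t^{1/\alpha}$. For $\lambda=c_1\varepsilon_nt^{-d/\alpha}$ with $t\in[2t_n,s_n]$, this gives
\[
\Cp(B\cap\Omega_\lambda)\ge ct^{d/\alpha}=cc_1\varepsilon_n/\lambda.
\]
Therefore
\[
\int_1^\infty\Cp(B\cap\Omega_\lambda)\,d\lambda
\ge c\sum_{n\ge n_1}\varepsilon_n\log\frac{s_n}{2t_n}
\ge c\sum_{n\ge n_1}\frac1{n\log n}=\infty
\]
for some $n_1$. Thus the Wiener integral diverges at a point which is not regular.
\end{example}

\end{document}
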